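\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newcommand{\Irr}{{\mathrm{Irr}}}
\newcommand{\Sym}{{\mathrm{Sym}}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\SSS}{{\sf S}}
\newcommand{\AAA}{{\sf A}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\RS}{{}^{*}\!R}

\begin{document}
\title[Symmetric powers and zeros of characters]
{Symmetric Powers and the Zeros of Characters of Finite Simple Groups}
\author{Claude}
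\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $G$ be a finite group and let $V$ be an irreducible $\CC G$-module with character $\chi$. When $G$ is a monodromy group or a Galois group, one observes the distribution of the traces $\chi(g)$ and would like to recognize $G$ and $V$ from it. Guralnick and Tiep \cite{GT1}, \cite{GT2} proved two recognition theorems of this kind: Larsen's conjecture on the eighth moment, cf. \cite{Ka}, and the conjecture of Koll\'ar and Larsen on the irreducibility of $\Sym^{k}(V)$. Both assume that a tensor power of $V$, or a part of it, decomposes exactly as it does under a classical group. The finite groups that come closest to this behaviour do so in their smallest representations.

Behind these theorems lies a question in which nothing is assumed about tensor powers: for which pairs $(G,V)$ is the distribution of traces non-degenerate at all? This paper answers the question for all finite quasisimple groups. The answer depends only on the degree of $\chi$, through the following number, which we call the {\it level}:
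$$\ell(\chi) := \left\{ \begin{array}{ll}
 \frac{1}{r}\log_{q}\chi(1)_{p'} & \mbox{if } G/Z(G) \mbox{ is of Lie type and rank } r \mbox{ over } \FF_{q},\\[1mm]
 \log_{n}\chi(1) & \mbox{if } G/Z(G) = \AAA_{n}.\end{array}\right.$$
Here $p$ is the defining characteristic and $r$ is the rank of the algebraic group. For sporadic groups put $\ell(\chi) := 0$; for the finitely many groups with several descriptions, choose any one. Let
$$\delta := 1 - \frac{1+\log\log 2}{\log 2} = 0.08607\ldots$$
be the exponent in Erd\H{o}s' multiplication table problem \cite{Fo}.

\begin{theor}\label{main}
{\sl There is an absolute constant $C$ with the following property. Let $G$ be a finite quasisimple group of Lie type, let $V$ be an irreducible $\CC G$-module whose character has level $\ell \geq 3$, and let $k \geq 1$. Then all elements of $G$, apart from a proportion of at most
$$C\,(\log k\ell)^{C}\,\ell^{-\delta},$$
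have trace zero on each of $V, \Sym^{2}(V), \ldots ,\Sym^{k}(V)$. The exponent $\delta$ cannot be increased, even for $k=1$.}
\end{theor}

By Newton's identities the conclusion says that $\chi(g) = \chi(g^{2}) = \cdots = \chi(g^{k}) = 0$. So it holds equally for exterior powers and all other Schur functors of degree between $1$ and $k$. The bound is uniform in the rank and the field, and it is non-trivial for $k$ as large as $\exp(\ell^{c})$, with $c > 0$ absolute.

Let $\sigma(\chi)$ denote the proportion of $g \in G$ with $\chi(g) \neq 0$. The level controls $\sigma(\chi)$ from both sides.

\begin{theor}\label{both}
{\sl Let $G$ be a finite quasisimple group and let $\chi \in \Irr(G)$ have level $\ell$.

{\rm (i)} If $\ell \geq 3$, then $\sigma(\chi) \leq C(\log \ell)^{C}\ell^{-\delta}$ with $C$ absolute.

{\rm (ii)} If $\ell \leq B$, then $\sigma(\chi) \geq c(B)$, where $c(B) > 0$ depends only on $B$.}
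\end{theor}

Proposition \ref{level} describes the characters of bounded level of the classical groups explicitly. For $SL_{n}(q)$ with $n$ large, they are the characters whose semisimple label has an eigenspace of bounded codimension, carrying a partition with a row or a column of length $n-O(1)$. The Weil characters and the Steinberg character are examples.

Write $M_{a}(\chi) := |G|^{-1}\sum_{g \in G}|\chi(g)|^{a}$.

\begin{corol}\label{law}
{\sl Let $\chi_{1},\chi_{2}, \ldots$ be irreducible characters of finite quasisimple groups. The following conditions are equivalent.

{\rm (i)} $\ell(\chi_{i}) \to \infty$.

{\rm (ii)} $\sigma(\chi_{i}) \to 0$.

{\rm (iii)} The value distribution of $\chi_{i}$ tends to the point mass at $0$.

{\rm (iv)} $M_{1}(\chi_{i}) \to 0$.}
\end{corol}

Thus a lower bound for the first absolute moment already confines $\chi$ to an explicit list. So does an upper bound for any moment beyond the second, integral or not.

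\begin{corol}\label{moment}
{\sl Let $\chi$ be an irreducible character of a finite quasisimple group and let $a > 2$ be real. Then, with $C$ absolute,
$$\ell(\chi) \leq C M_{1}(\chi)^{-24} \quad\mbox{and}\quad \ell(\chi) \leq C M_{a}(\chi)^{24/(a-2)}.$$}
\end{corol}

It is known that {\it most} characters vanish almost everywhere: see Miller \cite{Mi} for $\SSS_{n}$, Gallagher, Larsen and Miller \cite{GLM} for $GL_{n}(q)$, and Larsen and Miller \cite{LM} for the character tables of groups of Lie type of large rank. Theorem \ref{both} treats each character and determines the exceptions. It is an analogue for irreducible characters of the theorems of \L uczak and Pyber \cite{LP} and of Fulman and Guralnick \cite{FG} on elements fixing a subset or a subspace. For subsets, the exponent $\delta$ was found by Eberhard, Ford and Green \cite{EFG}. For the compact group $U(N)$, large exterior and symmetric powers of the natural module have traces tending to zero in probability \cite{NPS}, \cite{VX}. Our level is a variant of the character level of Guralnick, Larsen and Tiep \cite{GLT}, made invariant under Alvis--Curtis duality by passing to the $p'$-part of the degree. We do not treat Brauer characters or outer cosets, and our asymptotic statements do not replace the exact lists of \cite{GT1}, \cite{GT2}.

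\medskip
The proof runs as follows. The semisimple part of a random element of a classical group lies in a maximal torus whose type $w$ is a uniformly random signed permutation, and it is regular on all but a few coordinates. If $\chi(g) \neq 0$, then Lusztig restriction can remove the remaining cycles of $w$ one at a time. This forces a fixed function on $\ZZ$, attached to $\chi$, to be tiled by intervals whose lengths are the cycle lengths of $w$. Theorem \ref{tile} shows that such a tiling is unlikely.

For unipotent characters the removal rule is due to Asai \cite{As}, and it was turned into a Murnaghan--Nakayama rule by L\"ubeck and Malle \cite{LuM}. The symplectic and even orthogonal groups in odd characteristic need a further argument, because terms could cancel on passing to a group with connected centre; for large characteristic see Waldspurger \cite{W}. Proposition \ref{rule} excludes such cancellation for every $q$. It does so by comparing inner products through the Mackey formula, in the manner of \cite{BMM}.

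\medskip
We write $X \ll Y$ for $X = O(Y)$, and $X \asymp Y$ if also $Y \ll X$. Implied constants are absolute unless we say otherwise. When a parameter $M \geq 1$ has been fixed, $X \lesssim Y$ means $X \ll M^{O(1)}Y$. The symbols $\PP$ and $\EE$ denote probability and expectation. An interval is a finite set of consecutive integers, and its length is its cardinality. The semisimple part of $g$ is $g_{s}$.

\section{Preliminaries}

\subsection{Random permutations.}
Let $w$ be uniformly distributed in $\SSS_{n}$. Write $|c|$ for the length of a cycle $c$ of $w$, and $N(y)$ for the number of cycles of length at most $y$. Let $A(u)$ be the event that $w$ has an invariant set of size $u$.

\begin{lemma}\label{sieve}
{\sl If $0 \leq \xi_{j} \leq 2$ for all $j$, then
$$\EE\prod_{c}\xi_{|c|} \ll \exp\Bigl(\sum_{j \leq n}\frac{\xi_{j}-1}{j}\Bigr).$$
In particular, $\PP(N(y) \geq z) \ll y2^{-z}$ for $y \geq 1$.}
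\end{lemma}

\begin{proof}
The expectation is $a_{n}$, where $\sum_{i} a_{i}X^{i} = \exp(\sum_{j \leq n}\xi_{j}X^{j}/j)$. Differentiation gives $na_{n} = \sum_{j}\xi_{j}a_{n-j} \leq 2\exp(\sum_{j \leq n}\xi_{j}/j)$. For the last claim take $\xi_{j} = 2$ for $j \leq y$ and $\xi_{j} = 1$ otherwise.
\end{proof}

The next lemma applies the upper bound argument for the multiplication table, cf. \cite{EFG}, \cite{Fo}, on two scales at once.

\begin{lemma}\label{table}
{\sl Let $0 \leq u \leq n/2$ be an integer.

{\rm (i)} If $0 \leq \xi_{j} \leq 1$ for all $j$, and $\xi_{j} = 1$ for $j \leq u$, then
$$\EE\Bigl(1_{A(u)}\prod_{c}\xi_{|c|}\Bigr) \ll (u+1)^{-\delta}\exp\Bigl(\sum_{j \leq n}\frac{\xi_{j}-1}{j}\Bigr).$$

{\rm (ii)} Let $\max(1,u) \leq U \leq y$, $2y \leq h \leq x/4$ and $x \leq n/2$. Consider the event that $A(u)$ holds, no cycle has length in $(U,y]$, and some union of cycles of length $> 2y$ has size in $[x-h,x+h]$. Its probability is
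$$\ll (u+1)^{-\delta}\cdot\frac{U}{y}\cdot\frac{h}{y}\cdot\Bigl(\frac{x}{y}\Bigr)^{-\delta}.$$}
\end{lemma}

\begin{proof}
Put $\beta := 1/\log 2$ and $\gamma := \log_{2}\beta$, so that $1 < \beta < 2$ and $\beta-1-\gamma = -\delta$. For $\rho, X \geq 1$ and any $N$,
\begin{equation}\label{tilt}
  1 \leq \rho^{-\gamma}\beta^{N} + X\rho^{1-\gamma}(\beta/2)^{N}.
\end{equation}
Indeed, the first term is at least $1$ if $N \geq \log_{2}\rho$, and the second is at least $1$ otherwise. Note also that, for class functions $\Phi$ and $\Psi$, the expectation of $\sum_{A}\Phi(w|_{A})\Psi(w|_{A^{c}})$, summed over the invariant sets $A$ of size $u$, is the product of the means of $\Phi$ on $\SSS_{u}$ and of $\Psi$ on $\SSS_{n-u}$. The analogous formula holds for pairs of disjoint invariant sets.

(i) For $u = 0$ use Lemma \ref{sieve}. Otherwise apply (\ref{tilt}) with $\rho = u$, $N = N(u)$, and $X$ the number of invariant sets of size $u$. Let $Z$ be the exponential in the statement. By Lemma \ref{sieve}, the first term contributes $\ll u^{-\gamma}u^{\beta-1}Z$. Since $n-u \geq \max(u,n/2)$, the second contributes $\ll u^{1-\gamma}\cdot u^{\beta/2-1}\cdot u^{\beta/2-1}Z$. Both equal $u^{-\delta}Z$.

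(ii) Apply (\ref{tilt}) with $\rho = x/y$, with $N$ the number of cycles of length in $(2y,x]$, and with $X$ the number of unions as in the statement. If $u \geq 1$, multiply by the inequality used in (i). Now expand and apply Lemma \ref{sieve} to each term. The sets counted in the two inequalities are disjoint, and at least $x/2$ points lie outside them.

A set of size $u$ contributes the factor $u^{\beta/2-1}$. The unions of long cycles have $O(h)$ possible sizes, and together they contribute $(h/y)\rho^{\beta/2-1}$. The remaining points contribute the product of three factors: $U/y$; then $u^{\beta-1}$ or $u^{\beta/2-1}$ (omitted if $u=0$); and $\rho^{\beta-1}$ or $\rho^{\beta/2-1}$, according to the term. In every term the powers combine, as in (i), to at most the stated bound.
\end{proof}

\subsection{Partitions and symbols.}\label{labels}
A {\it label} is a partition or one of Lusztig's symbols. Labels of rank $m$ parametrize the unipotent characters of the classical groups $GL_{m}(q)$, $GU_{m}(q)$, $Sp_{2m}(q)$, $SO_{2m+1}(q)$, $SO^{\pm}_{2m}(q)$, cf. \cite[Ch. 4]{GM}. A symbol with equal rows is {\it degenerate}; in positive rank it labels two characters. The trivial group $SO_{0}$ has the degenerate symbol of rank $0$, and $SO^{\pm}_{2}$ have non-degenerate symbols of rank $1$. Partitions count as non-degenerate.

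We view a label as $d$ rows of beads on $\ZZ$, with $d = 1$ for the $\beta$-set of a partition and $d = 2$ for a symbol, and with all sufficiently negative positions occupied. Let $P(j)$ be the number of beads in positions $\geq j$, and $Q(j)$ the number of gaps in positions $< j$. Shift the rows simultaneously so that $Q(j)-P(j) = dj+d_{0}$ with $0 \leq d_{0} < d$. The {\it content function} of the label is
$$f(j) := \min\{P(j),Q(j)\}.$$
For a partition it counts the boxes on the $j^{\rm th}$ diagonal. In general $f$ is non-decreasing on $j < 0$ and non-increasing on $j \geq 0$, and consecutive values differ by at most $d$.

A {\it move of length} $h > 0$ takes a bead in position $x$ to a gap in position $x-h$. It removes a hook if it stays within a row, and a cohook otherwise. A move lowers the rank by $h$, and it subtracts from $f$ the indicator function of the interval $(x-h,x]$. A label without moves has rank $0$ and $f = 0$. Hence the rank is $|f| := \sum_{j}f(j)$.

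Write the support of $f$ as $[-b,a)$ with $a,b \geq 0$, and put
$$t := \sum_{j}\max\{f(j)-1,0\}, \qquad \kappa(f) := t+\min(a,b) = |f|-\max(a,b).$$

\begin{lemma}\label{hook}
{\sl Let $\rho$ be a unipotent character whose label has rank $m$ and content function $f$. Then
$$m\kappa(f)/4 - O(m) \leq \log_{q}\rho(1)_{p'} \leq 2m\kappa(f)+O(m).$$}
\end{lemma}

\begin{proof}
By the hook formula \cite{O}, \cite[\S\S4.3, 4.4]{GM}, $\rho(1)_{p'}$ equals, up to a factor $2^{O(m)}$, the $p'$-part of the group order divided by a product of terms $q^{h} \pm 1$, one for each possible move, $h$ being its length. There are at most $3m$ possible moves. Indeed, if there is any move then there is one of length $1$, and making it lowers their number by at most $3$. Thus $\log_{q}\rho(1)_{p'} = dm^{2}/2-S+O(m)$, where $S$ is the sum of the lengths of the possible moves. Now
$$S = \sum_{j}P(j)Q(j) = d\sum_{j}|j|f(j)+\sum_{j}f(j)^{2}+O(m).$$

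Let $x := \max(a,b) = m-\kappa(f)$. Then $S \geq dx^{2}/2-O(m)$, which gives the upper bound. The monotonicity of $f$ gives $\sum|j|f(j) \leq m(x+1)/2$. Since $f$ changes by at most $2$ at each step, $\max f \leq 1+2\sqrt{t} \leq 5+t/4$. So $S \leq dmx/2+m\kappa(f)/4+O(m)$, which gives the lower bound.
\end{proof}

\section{Tilings by random cycles}
Let $f$ be a content function with $|f| = n-v$, let $w \in \SSS_{n}$, and let $\Sigma$ be a $w$-invariant set. We say that $(w,\Sigma)$ {\it tiles} $f$ if the following holds for every set $\DC$ of cycles of $w$ disjoint from $\Sigma$. There are a subset $\DC' \subseteq \DC$, intervals $I_{c}$ of length $|c|$ for $c \in \DC'$, and a content function $f'$, such that
\begin{equation}\label{tiling}
  f = f'+\sum_{c \in \DC'}1_{I_{c}}, \qquad |f'| \leq m := n-\sum_{c \in \DC}|c|.
\end{equation}
In this situation the cycles in $\DC \setminus \DC'$ have total length $v-m+|f'|$. In particular $|f'| \geq m-v$.

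This section contains the combinatorial core of the paper.

\begin{theor}\label{tile}
{\sl Suppose that $0 \leq v \leq n/2$, $K := v+\kappa(f) \geq 3$, and $M \geq (\log K)^{2}$. The probability that $(w,\Sigma)$ tiles $f$ for some invariant set $\Sigma$ with $|\Sigma| \leq M$ is $\lesssim K^{-\delta}$.}
\end{theor}

\begin{proof}
Applying Lemma \ref{sieve} at the powers of $2$, we see that, outside an event of probability $O(1/K)$, we have $N(y) \leq \log^{2}(Ky)$ for all $y \geq 1$. We consider only such $w$, and we assume that $(w,\Sigma)$ tiles $f$. Put $\omega(y) := M+\log^{2}(K(y+1))$, so that $\omega(K) \ll M$. Let $r := \max f$.

\smallskip
1) Apply (\ref{tiling}) to the set of all cycles disjoint from $\Sigma$. Write $f'$ as a sum of at most $M$ indicator functions of points, so that $f$ is a sum of indicator functions of intervals. Whenever one interval begins immediately after another ends, join the two. When this process stops, every interval begins where $f$ increases and ends where $f$ decreases. Since $f$ is unimodal, exactly $r$ intervals remain. Their lengths lie in a set $E$ which depends only on $f$ and has at most $r^{2}$ elements.

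Let $u_{1} \leq n/2$ be the second largest length, with $u_{1} := 0$ if $r = 1$. The longest interval lies in the support of $f$, so $t \leq (r-1)u_{1}$. Each of the other intervals contains a point coming from $f'$ or an $I_{c}$ with $|c| \leq u_{1}$. Hence $r-1 \leq M+N(u_{1})$.

Put $u_{0} := \max(u_{1},v)$. Taking the cycles that make up the second longest interval, or else the cycles in $\DC \setminus \DC'$, we see that $A(u)$ holds for some integer $u \geq 0$, where
\begin{equation}\label{pairs}
\begin{array}{c}
  u_{0} \in E \cup \{v\}, \qquad u_{0}-M \leq u \leq u_{0} \leq n/2,\\[1mm]
  r \leq 2\omega(u_{0}), \qquad t+v \leq ru_{0}.
\end{array}
\end{equation}
There are $O(r^{2}M)$ pairs $(u_{0},u)$ satisfying (\ref{pairs}). Fix one of them. It suffices to show that our assumptions and $A(u)$ hold together with probability $\lesssim K^{-\delta}/r^{2}$.

By Lemma \ref{table}(i), $\PP(A(u)) \lesssim (u_{0}+1)^{-\delta}$. If $u_{0} \geq K$ this is enough, because $\omega(u_{0})^{2}u_{0}^{-\delta} \lesssim K^{-\delta}$. So let $u_{0} < K$, whence $r \lesssim 1$. Put $U := ru_{0}+M$. Then
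$$\max(u,\ t+v,\ M) \leq U \lesssim u+1.$$
If $U \geq K/2$, Lemma \ref{table}(i) is again enough. We may therefore assume that $x := \min(a,b) = K-t-v$ is at least $K/2$. Note that $x \leq \min(K,n/2)$.

\smallskip
2) Let $y$ run through $U, 2U, 4U, \ldots$, and put $h_{y} := 10y\omega(K)$. Let $y_{0}$ be the first value with $h_{y} > x/4$. Then $K \lesssim y_{0} \leq n$. By Lemma \ref{table}(i), the probability that $A(u)$ holds and no cycle has length in $(U,y_{0}]$ is
$$\ll (u+1)^{-\delta}U/y_{0} \lesssim U^{1-\delta}/y_{0} \leq y_{0}^{-\delta} \lesssim K^{-\delta}.$$

Otherwise there is $y < y_{0}$ such that no cycle has length in $(U,y]$ and some cycle $c_{0}$ has length in $(y,2y]$. As $|c_{0}| > M$, this cycle is disjoint from $\Sigma$. Apply (\ref{tiling}) to the set of all other cycles disjoint from $\Sigma$. Now $U < m \leq 3y$, and so
$$t < |f'| \leq 3y.$$
If the $I_{c}$ covered the support of $f'$, we would have $f-1 \geq f'$ there, and hence $t \geq |f'|$. So some point $j_{0}$ in the support of $f'$ lies in no $I_{c}$. Since $f'$ is a content function, $|j_{0}| \leq 3y$.

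The intervals to the right of $j_{0}$ have total length $\sum_{j > j_{0}}(f(j)-f'(j))$. This differs from $a$ by at most $1+|j_{0}|+t+|f'| \leq 8y$. Likewise, the total length of the intervals to the left differs from $b$ by at most $8y$. Discarding the cycles of length at most $2y$ changes these totals by at most $2yN(2y) \leq 2y\omega(K)$. So some union of cycles of length $> 2y$ has size within $h_{y}$ of $x$. By Lemma \ref{table}(ii), the probability of all this is
$$\lesssim U^{-\delta}(U/y)(x/y)^{-\delta} \ll K^{-\delta}(U/y)^{1-\delta}.$$
Summing over $y$ completes the proof.
\end{proof}

\section{Classical groups}
Here $\GC$ is a simply connected group with Frobenius map $F$ and Weyl group $W$, and $G = \GC^{F}$ is one of
$$SL_{n}(q),\quad SU_{n}(q),\quad Sp_{2n}(q),\quad Spin_{2n+1}(q)\ (q \mbox{ odd}),\quad Spin^{\pm}_{2n}(q),$$
with $n \geq 10$. Our goal is:

\begin{theor}\label{classical}
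{\sl The upper bound in Theorem \ref{main} holds for these groups.}
\end{theor}

\subsection{Generalities.}
We write the roots in the usual coordinates $\eps_{1}, \ldots ,\eps_{n}$. On the characters of an $F$-stable maximal torus, $F$ acts as $qw$ (as $-qw$ for $SU_{n}$). The {\it type} $w$ is a permutation in type $A$ and a signed permutation otherwise. It is defined up to $W$-conjugacy and ranges over a coset $\Omega$ of $W$. Let $T_{w}$ be the group of $F$-fixed points of a torus of type $w$.

If $w$ is uniform in $\Omega$, its underlying permutation is uniform in $\SSS_{n}$. Outside type $A$, given this permutation, any $j$ cycles have prescribed signs with probability at most $2^{1-j}$. The following consequence of Steinberg's counting theorems is essentially in \cite{Le}.

\begin{lemma}\label{couple}
{\sl Choose $g \in G$ uniformly, and then choose uniformly an $F$-stable maximal torus $\TC$ containing $\tau := g_{s}$. Then the type of $\TC$ is distributed as the class of a uniform element $w \in \Omega$. Given $\TC$, the element $\tau$ is uniform in $\TC^{F}$.}
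\end{lemma}

\begin{proof}
Let $z(\tau)$ be the number of roots trivial on $\tau$. The connected group $C_{\GC}(\tau)$ has $q^{z(\tau)}$ rational unipotent elements and the same number of $F$-stable maximal tori. So every pair $(\TC,\tau)$ has probability $1/|G|$. The number of tori of type $w$ is $|G|/(|T_{w}|\cdot|C_{W}(w)|)$.
\end{proof}

Fix $k \geq 1$. Call a coordinate {\it singular} if it is involved in a root $\alpha$ such that $\alpha(\tau)$ has order at most $k$. The set $\Sigma$ of singular coordinates is $w$-invariant, because $\tau$ is fixed by $F$.

\begin{lemma}\label{sing}
{\sl We have $\EE z(\tau) \ll q^{-1/4}$, and $\PP(|\Sigma| > y^{2}) \ll k^{2}2^{-y/8}$ for $y \geq 1$.}
\end{lemma}

\begin{proof}
Fix $w$ and a root $\alpha$, and let $j$ be the length of the longest cycle containing a coordinate involved in $\alpha$. We claim that $|\alpha(T_{w})| \gg q^{j/4}$.

In $GL$, $GU$, $Sp$ or $SO$, the torus of type $w$ is a direct product of cyclic groups, one for each cycle. The factor for our cycle has order $q^{j} \pm 1$, and the coordinates of the cycle restrict to it as $x \mapsto x^{\pm q^{i}}$, $0 \leq i < j$. Up to an automorphism of this factor, $\alpha$ restricts to $x$, $x^{2}$, or $x^{1 \pm q^{i}}$ with $0 < i \leq j/2$. So its image has order $\gg q^{j/2}$. Passing to a spin group costs a factor of at most $2$. Passing to $SL$ or $SU$ costs a factor of at most $q+1$, which is acceptable if $j \geq 4$. If $j < 4$ it costs nothing, since the determinant can be adjusted on a cycle not involved in $\alpha$. This proves the claim.

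For a given $j$, the expected number of such roots is $O(j)$. Hence $\EE z(\tau) \ll \sum_{j}jq^{-j/4} \ll q^{-1/4}$. Similarly, a cycle of length $> y$ meets $\Sigma$ with probability $\ll k^{2}\sum_{j > y}jq^{-j/4}$. If none does, then $|\Sigma| \leq yN(y)$, and Lemma \ref{sieve} applies.
\end{proof}

We use the following facts about connected reductive groups of classical type. Lusztig induction $R_{L}$ and its adjoint $\RS_{L}$ are transitive, preserve Lusztig series and central characters, and satisfy the Mackey formula \cite{BM}. Moreover $R_{L}$ commutes with restriction along regular embeddings and central isogenies. General references are \cite{DM} and \cite{GM}.

\smallskip
(F1) \cite[Ch. 12]{DM} If an $F$-stable Levi subgroup $\LC$ contains the connected centralizer of $g_{s}$, then $\chi(g) = \RS_{L}\chi(g)$. For a maximal torus $T$ and any $\tau \in T$, the value $\RS_{T}\chi(\tau)$ is a linear combination of the $\chi(g)$ with $g_{s} = \tau$.

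\smallskip
(F2) \cite{L1}, \cite{L2} Let $\chi \in \EC(G,s)$, let $D := C^{\circ}_{\GC^{*}}(s)^{F}$, and let $A := C_{\GC^{*}}(s)^{F}/D$. Let $\tilde{\chi}$ lie above $\chi$ in a regular embedding. Its Jordan correspondent gives a unipotent character $\rho$ of $D$, well defined up to the action of $A$. We have $\tilde{\chi}(1) = (G^{*}:D)_{p'}\rho(1)$, and $\tilde{\chi}|_{G}$ is a sum of $|A_{\rho}|$ distinct conjugates of $\chi$. Up to a sign independent of $T$, $\la \chi,R_{T}(s) \ra$ is the sum of the $\la \rho_{1},R^{D}_{T^{*}}(1) \ra$ over the characters $\rho_{1}$ in the $A$-orbit of $\rho$.

\smallskip
(F3) \cite{FS}, \cite[\S4.7]{GM} If the centre is connected, Jordan decomposition commutes, up to sign, with Lusztig induction.

\smallskip
(F4) \cite{As}, \cite[\S4.6]{GM}, \cite{LuM} Let $L$ be a Levi subgroup of a classical group, and suppose that $L$ is the product of a smaller classical group of the same kind and a torus whose type is one cycle of length $j$. Let $\rho$ and $\rho_{1}$ be unipotent characters of the group and of $L$, with labels $\Lambda$ and $\Lambda_{1}$. Then $\la R_{L}\rho_{1},\rho \ra = 0$ unless $\Lambda_{1}$ arises from $\Lambda$ by a move of length $j$, which changes rows exactly when the cycle is negative. If $\Lambda_{1}$ does arise in this way, the multiplicity is $\pm 1$ when $\Lambda$ is non-degenerate, and it has absolute value at most $1$ when $\Lambda_{1}$ is non-degenerate.

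\subsection{Lusztig induction and content functions.}
Let $H_{m}$ run through one of the series $GL_{m}(q)$, $GU_{m}(q)$, $Sp_{2m}(q)$, $SO_{2m+1}(q)$, $SO^{\pm}_{2m}(q)$, always meaning the fixed points of the connected group. Fix $\lambda \in \{1,-1\}$. For $\chi \in \EC(H_{m},s)$, the $\lambda$-eigenspace of $s$ on the natural module of the dual group contributes a factor to $D$. On this factor $\rho$ has a label of rank at most $m$, which does not depend on the choice of $\rho$. Let $f_{\chi}$ be its content function.

\begin{propo}\label{rule}
{\sl Let $L = T \times H_{m}$ be a Levi subgroup of $H_{m+j}$, where the type of the torus $T$ is one cycle of length $j$. Let $\theta \in \Irr(T)$, $\psi \in \Irr(H_{m})$, $\chi \in \Irr(H_{m+j})$, and suppose that $\la R_{L}(\theta \otimes \psi),\chi \ra \neq 0$. Then $f_{\chi}-f_{\psi}$ is zero or the indicator function of an interval of length $j$.}
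\end{propo}

\begin{proof}
The eigenvalues of the element of $T^{*}$ dual to $\theta$ form one orbit under the Frobenius map (and inversion, outside type $A$). On passing from the centralizer in $L^{*}$ to the one in $H_{m+j}^{*}$, only the factor attached to this orbit changes, and it changes as in (F4). So (F3) and (F4) settle the case of connected centre. It remains to treat $Sp_{2m}(q)$ and $SO^{\pm}_{2m}(q)$ with $q$ odd. Fix $T$ and $\theta$, and for all $m$ write
$$[\psi,\chi] := \la R_{L}(\theta \otimes \psi),\chi \ra.$$

1) Embed $H = H_{m+j}$ in the connected conformal group $\tilde{H}$, with corresponding Levi subgroup $\tilde{L}$. Let $\mu$ be the non-trivial character of $\tilde{H}/Z(\tilde{H})H$, a group of order $2$. An element of $\tilde{L}$ with non-square multiplier centralizes $T$ and induces diagonal automorphisms of $H_{m}$ and $H$. Denote their action on characters by $\dagger$, so that $[\psi^{\dagger},\chi^{\dagger}] = [\psi,\chi]$. Call a character {\it stable} if $\dagger$ fixes it.

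By (F2), a character is unstable exactly when all its symbols of type $D$ are non-degenerate. There is one such symbol for $Sp$, at the eigenvalue $-1$, and there are two for $SO$, at the eigenvalues $\pm 1$.

Choose $\tilde{\chi} \in \Irr(\tilde{H})$ above $\chi$ and $\tilde{\psi} \in \Irr(\tilde{L})$ above $\theta \otimes \psi$, with the same central character on $Z(\tilde{H})$. (If this is impossible, then $[\psi,\chi] = [\psi,\chi^{\dagger}] = 0$.) Frobenius reciprocity gives
$$\sum_{\chi_{1} \in \{\chi,\chi^{\dagger}\}}[\psi,\chi_{1}] =
  \sum_{\psi_{1} \in \{\tilde{\psi},\mu\tilde{\psi}\}}\la R_{\tilde{L}}\psi_{1},\tilde{\chi} \ra,$$
where each sum is over a set with one or two elements. Here $\mu\tilde{\psi} = \tilde{\psi}$ exactly when $\psi$ is unstable, and similarly for $\chi$.

It follows that $[\psi,\chi] = \la R_{\tilde{L}}\tilde{\psi},\tilde{\chi} \ra$ if exactly one of $\psi$, $\chi$ is stable. If both are stable, $[\psi,\chi]$ is a sum of two such multiplicities. In these cases (F3) and (F4) give the result. If both are unstable, they give
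\begin{equation}\label{sum}
  [\psi,\chi]+[\psi^{\dagger},\chi] = \la R_{\tilde{L}}\tilde{\psi},\tilde{\chi} \ra \in \{0,\pm 1\}.
\end{equation}
So it suffices to prove, by induction on $m$, that
\begin{equation}\label{nocancel}
  [\psi,\chi]\cdot[\psi^{\dagger},\chi] = 0 \quad\mbox{whenever } \psi \mbox{ and } \chi \mbox{ are unstable.}
\end{equation}
By (\ref{sum}), each of these products of integers is at most $0$.

\smallskip
2) Fix an unstable $\psi \in \Irr(H_{m})$. Put
$$S^{+} := \sum_{\chi\ {\rm stable}}[\psi,\chi]^{2}, \qquad S^{-} := \sum_{\varphi\ {\rm stable}}[\varphi,\psi]^{2},$$
where $\varphi \in \Irr(H_{m-j})$. The second sum is empty if $H_{m}$ has no Levi subgroup $T \times H_{m-j}$. We claim that $S^{+} \leq S^{-}$.

Suppose that $S^{+} \neq 0$. Then $\theta$ is dual to a scalar $\pm 1$. The non-degenerate symbol of $\psi$ at this eigenvalue arises from a degenerate symbol $\Lambda$ by moving a bead from some position $x$ to $x-j$. The positions $x$ and $x-j$ are then the only ones carrying a single bead, so $\psi$ determines $\Lambda$. The two characters labelled by $\Lambda$ are $\tilde{\chi}$ and $\mu\tilde{\chi}$, because $\mu$ fixes $R_{\tilde{L}}\tilde{\psi}$. They lie above the same $\chi$, and so $S^{+} = 1$ by (F4).

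Now move the second bead from $x$ to $x-j$. This is a move of the same kind, and it produces a degenerate symbol. By (F3), (F4) and step 1), we obtain a stable $\varphi$ with $[\varphi,\psi] = \pm 1$. So $S^{-} \geq 1$, as claimed.

\smallskip
3) We compute $\la R_{L}(\theta \otimes \psi),R_{L}(\theta \otimes \psi^{\dagger}) \ra$ by the Mackey formula. It is a sum over the double cosets $LxL$ for which $\LC \cap {}^{x}\LC$ contains an $F$-stable maximal torus. Let $X$ be the non-degenerate subspace of dimension $2j$ on which $T$ acts. Each of $X$ and $xX$ is the sum of the weight spaces belonging to one cycle of the common torus. So they are equal or orthogonal.

If $xX = X$, then $x$ normalizes $\LC$. The corresponding term is an inner product of two irreducible characters, so it is non-negative.

By Witt's theorem, the elements with $xX \perp X$ form at most one double coset, except possibly for $SO$ with $m = j$. It is represented by an element which interchanges $X$ and $xX$ and is trivial on their orthogonal complement. Its term is $\sum_{\varphi}[\varphi,\psi][\varphi,\psi^{\dagger}]$, which equals $S^{-}$ by the induction hypothesis. In the excepted case, the semisimple label of $\psi$ has both eigenvalues $\pm 1$, so it lies in no torus whose type is one cycle. Then all these terms vanish, and so does $S^{-}$.

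Therefore
$$S^{+}+\sum_{\chi\ {\rm unstable}}[\psi,\chi][\psi^{\dagger},\chi] \ \geq\ S^{-} \ \geq\ S^{+}.$$
Every summand is at most $0$, so (\ref{nocancel}) follows.
\end{proof}

\subsection{The level.}
We return to $G$ and $\chi \in \EC(G,s)$. Choose an $F$-stable maximal torus of $\GC^{*}$ containing $s$, of type $y$. Let $\Phi_{s}$ be the set of roots trivial on $s$, with Weyl group $W_{s}$. Call the orbits of $W_{s}$ on $\{1, \ldots ,n\}$ {\it blocks}, and the orbits of $\la W_{s},y \ra$ {\it components}. Another choice of torus replaces $y$ by an element of $W_{s}y$, so it does not affect these notions. Let $n-v$ be the size of a largest component, the {\it main} one. If $v \leq n/10$, exactly one of the following holds.

\smallskip
(a) The main component consists of $j_{0} \geq 2$ blocks. Then every cycle of $y$ in it has length divisible by $j_{0}$.

(b) $\GC$ is not of type $A$, and the main component is one block, on which $\Phi_{s}$ consists of the roots $\eps_{i}-\eps_{j}$ after a change of signs. Then $y$ multiplies the sum of these $\eps_{i}$ by a sign $\eta$ depending only on $s$. So every cycle of $y$ of length $j$ in this block has sign $\eta^{j}$.

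(c) The main component is one block, and either $\GC$ is of type $A$ or $\Phi_{s}$ contains all roots $\pm\eps_{i}\pm\eps_{j}$ supported on this block.

\smallskip
Call $\chi$ {\it non-generic} if $v \leq n/10$ and (c) holds, and {\it generic} otherwise.

Let $\chi$ be non-generic, and let $\pi : \GC \to \HC$ be the natural map to the matrix group with $\HC^{F} = H_{n}$. Then $\chi = \chi_{0} \circ \pi$ for some $\chi_{0} \in \Irr(H_{n})$. For $Sp$ there is nothing to prove, and the main component corresponds to an eigenvalue $\lambda = \pm 1$ of $s$. In the other cases, $s$ has a unique lift $\hat{s} \in \HC^{*}$ whose $1$-eigenspace has more than half the dimension of the natural module, and we put $\lambda := 1$. By uniqueness $\hat{s}$ is fixed by $F$, so $\chi$ is a constituent of $\chi_{0} \circ \pi$ for some $\chi_{0} \in \EC(H_{n},\hat{s})$. No other scalar multiple of $\hat{s}$ is conjugate to $\hat{s}$. Hence no non-trivial character of the cyclic group $H_{n}/\pi(G)$ fixes $\chi_{0}$, and $\chi_{0} \circ \pi$ is irreducible.

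Put $f_{\chi} := f_{\chi_{0}}$, so that $|f_{\chi}| = n-v$. Define
$$K(\chi) := \left\{\begin{array}{ll} v+\kappa(f_{\chi}) & \mbox{if } \chi \mbox{ is non-generic},\\ n & \mbox{if } \chi \mbox{ is generic}.\end{array}\right.$$

\begin{propo}\label{level}
{\sl $\ell(\chi)+1 \asymp K(\chi)+1$.}
\end{propo}

\begin{proof}
Let $\Delta$ be the number of positive roots outside $\Phi_{s}$. By (F2) and the order formula,
$$\log_{q}\chi(1)_{p'} = \Delta+\log_{q}\rho(1)_{p'}+O(n).$$
Every pair of coordinates in different blocks contributes to $\Delta$. In case (b), so does every pair in the main block. Hence $\Delta \gg n^{2}$ for generic $\chi$, while $\chi(1) \leq q^{O(n^{2})}$ always.

For non-generic $\chi$ we have $nv/2 \leq \Delta \leq 2nv+O(n)$. The components other than the main one contribute between $0$ and $O(v^{2})$ to $\log_{q}\rho(1)_{p'}$. Lemma \ref{hook} gives the contribution of the main component.
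\end{proof}

To prove Theorem \ref{classical}, we may now assume that $K := K(\chi)$ is large. Put $M := (\log kK)^{4}$, and choose $g$, $\TC$, $w$, $\tau$ as in Lemma \ref{couple}. By Lemma \ref{sing}, $|\Sigma| > M$ with probability $O(1/K)$. So it suffices to show that the event
\begin{equation}\label{event}
  |\Sigma| \leq M \quad\mbox{and}\quad \chi(g^{e}) \neq 0 \mbox{ for some } 1 \leq e \leq k
\end{equation}
has probability $\lesssim K^{-\delta}$.

For a set $\DC$ of cycles of $w$ disjoint from $\Sigma$, let $\LC_{\DC} \geq \TC$ be the Levi subgroup whose roots are those involving no coordinate in these cycles. It is $F$-stable, and it contains $C_{\GC}(\tau^{e})$ for all $1 \leq e \leq k$.

\subsection{Non-generic cases.}
Assume that $\chi$ is non-generic and that (\ref{event}) holds. The Levi subgroup of $H_{n}$ corresponding to $\LC_{\DC}$ is $\prod_{c \in \DC}T_{c} \times H_{m}$, where the torus $T_{c}$ has type $c$ and $m = n-\sum_{c \in \DC}|c|$. By (F1), the Lusztig restriction of $\chi_{0}$ to this subgroup is non-zero.

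By transitivity we can remove the tori $T_{c}$ one at a time, and Proposition \ref{rule} then gives (\ref{tiling}) for $f = f_{\chi}$. Thus $(w,\Sigma)$ tiles $f_{\chi}$. Theorem \ref{tile} yields the required bound.

\subsection{Generic cases.}
Assume that $\chi$ is generic and that (\ref{event}) holds. Now $K = n$. We may assume $M \leq n/100$, as otherwise the required bound is trivial.

Let $\DC$ consist of all cycles disjoint from $\Sigma$. By (F1) we have $\RS_{L_{\DC}}\chi \neq 0$. So, after conjugation, $s$ lies in an $F$-stable maximal torus of the dual Levi subgroup. The type $y$ of this torus has all the cycles of $\DC$, with their signs, among its cycles. Each of them lies inside one component, and together they miss at most $M$ coordinates. Hence, if some union of components has size $u_{0}$, then $A(u)$ holds for some $u \in [u_{0}-M,u_{0}]$.

Suppose that $v > n/10$. Some union of components has size between $n/10$ and $9n/10$. Passing to the complement if necessary, we get a fixed $u_{0} \in [n/10,n/2]$. By Lemma \ref{table}(i), the probability of (\ref{event}) is $\lesssim n^{-\delta}$.

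Suppose that $v \leq n/10$ and that (a) or (b) holds. Take $u_{0} = v$ and put $U := v+M$. Every cycle of $w$ of length $> U$ belongs to $\DC$ and lies in the main component. In case (a), put $\xi_{j} := 0$ for those $j > U$ not divisible by $j_{0}$. In case (b), put $\xi_{j} := 1/2$ for all $j > U$, to account for the prescribed signs. Let the other $\xi_{j}$ be $1$. By Lemma \ref{table}(i), the probability of (\ref{event}) is
$$\ll \sum_{\max(0,v-M) \leq u \leq v}(u+1)^{-\delta}(U/n)^{1/2} \lesssim U^{-\delta}(U/n)^{1/2} \leq n^{-\delta}.$$
Theorem \ref{classical} is proved. \hfill $\Box$

\section{Alternating groups and their covers}
For these groups the tiling comes directly from the Murnaghan--Nakayama rule.

\begin{theor}\label{alt}
{\sl Theorem \ref{both} holds when $G/Z(G) = \AAA_{n}$.}
\end{theor}

\begin{proof}
In both parts we may ignore finitely many groups, so let $n$ be large.

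(i) Let $\chi$ be a faithful character of $2\AAA_{n}$. By Schur's theory \cite[Ch. 8]{HH}, $\chi$ is supported on the cycle types with all parts odd, together with at most one further type, which has distinct parts. By Lemma \ref{sieve}, $\sigma(\chi) \ll n^{-1/2}$. This suffices, since $\ell(\chi) \leq n$.

Otherwise $\chi$ lies below a character $\chi^{\nu}$ of $\SSS_{n}$. It equals $\chi^{\nu}$ or $\chi^{\nu}/2$, except possibly on one cycle type, where $\chi^{\nu} = \pm 1$. So $\sigma(\chi) \leq 2\sigma(\chi^{\nu})$. Let $f$ be the content function of $\nu$ and let $K := \kappa(f)$. The first row or the first column of $\nu$ has length at least $n-K$, so $\chi(1) \leq n^{K}$ and $\ell(\chi) \leq K$. If $\chi^{\nu}(w) \neq 0$, then $(w,\emptyset)$ tiles $f$. Apply Theorem \ref{tile} with $v = 0$ and $M = (\log K)^{2}$.

(ii) Let $\chi(1) \leq n^{B}$, with $n$ large in terms of $B$. Faithful characters of $2\AAA_{n}$ have exponential degree, so $\chi$ lies below some $\chi^{\nu}$. By \cite{R}, $\nu$ has a row or a column of length at least $n-j$, with $j$ bounded in terms of $B$. Hence $\chi$ is a constituent of the $j^{\rm th}$ power of the natural permutation character. The number of fixed points has bounded moments of every order, so $M_{4}(\chi)$ is bounded in terms of $B$. Finally, $\sigma(\chi) \geq 1/M_{4}(\chi)$ by the Cauchy--Schwarz inequality.
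\end{proof}

\section{Characters of bounded level}
We now establish the converse for the remaining families.

\begin{theor}\label{converse}
{\sl Theorem \ref{both}(ii) holds for groups of Lie type.}
\end{theor}

\begin{proof}
We may ignore finitely many groups, and hence take $G$ of simply connected type. Constants in this proof may depend on $B$. We use the following form of the uncertainty principle. If a non-zero function $\phi$ on a finite abelian group is a combination of $j$ linear characters, then $\|\phi\|_{\infty}^{2} \leq j\|\phi\|_{2}^{2}$. So $\phi$ is non-zero on a proportion of at least $1/j$ of the group.

\smallskip
1) Suppose that the rank is bounded; this includes all exceptional types. Choose a maximal torus $T$ with $\RS_{T}\chi \neq 0$. This function has at most $|W|$ linear constituents, so it is non-zero on at least $|T|/|W|$ elements. For large $q$, at least half of these are regular, and there it agrees with $\chi$. The class of a regular element has size $(G:T)$ and meets $T$ in at most $|W|$ elements. Hence $\sigma(\chi) \geq 1/(2|W|^{2})$.

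\smallskip
2) Now let $G$ be classical with $n$ large. By Proposition \ref{level}, $\chi$ is non-generic, and both $v$ and $\kappa(f_{\chi})$ are bounded. Put $\phi_{w} := \RS_{T_{w}}\chi$. We show that
\begin{equation}\label{tori}
  \PP(\phi_{w} \neq 0) \geq c > 0 \quad\mbox{for uniform } w \in \Omega.
\end{equation}

Write the type of a torus containing $s$ as $y = (y_{1},y_{2})$. Here $y_{1}$ acts on the $m = n-v$ coordinates of the main component, and ranges over a coset $Y_{1}$ of the corresponding factor $W_{1}$ of $W_{s}$. Fix $y_{2}$ such that
$$\zeta(y_{1}) := \la \chi,R_{T_{y}}(s) \ra$$
is not identically zero. By (F2) and Lusztig's multiplicity formula \cite[Thm. 4.23]{L1}, $\zeta$ is a linear combination of the restrictions to $Y_{1}$ of irreducible characters of $\SSS_{m}$, or of the hyperoctahedral group, whose labels have content function $f_{\chi}$.

The corresponding partitions or bipartitions have a row or a column of length $m-O(1)$, so there are boundedly many of them. After multiplication by a linear character, each of these characters occurs in a bounded power of the permutation character on $m$ or $2m$ points. So each has bounded fourth moment. Their non-zero restrictions to $Y_{1}$ have $L^{2}$-norm at least $1$, and any two are orthogonal or proportional. Therefore $\|\zeta\|_{4} \ll \|\zeta\|_{2}$. By the Cauchy--Schwarz inequality, $\zeta \neq 0$ on a proportion $c_{1} \gg 1$ of $Y_{1}$.

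Let $X(w)$ be the number of cosets $xW_{1} \subseteq W$ such that $x^{-1}wx = (y_{1},y_{2})$ with $y_{1} \in Y_{1}$ and $\zeta(y_{1}) \neq 0$. Then $\EE X = c_{1}$. Up to two choices, such a coset is determined by the signed images of the $v$ remaining coordinates, and these images lie in cycles of $w$ of length at most $v$. So $X \leq 2(1+2vN(v))^{v}$, and $\EE X^{2}$ is bounded by Lemma \ref{sieve}. Thus $\PP(X > 0) \geq (\EE X)^{2}/\EE X^{2} \gg 1$, which proves (\ref{tori}).

\smallskip
3) The number of linear constituents of $\phi_{w}$ is at most the number of $W$-conjugates of $s$ fixed by the Frobenius map of type $w$. The latter has mean $1$ over $\Omega$. So with probability at least $c/2$, the function $\phi_{w}$ is non-zero and has at most $2/c$ constituents. In the notation of Lemma \ref{couple}, it follows that $\phi_{w}(\tau) \neq 0$ with probability at least $c^{2}/4$.

By Lemma \ref{sing}, $\EE\log q^{z(\tau)}$ is bounded. Hence, with probability at least $c^{2}/8$, we have both $\phi_{w}(\tau) \neq 0$ and $q^{z(\tau)} \ll 1$. In that case (F1) shows that $\chi$ is non-zero on at least one of the $q^{z(\tau)}$ elements with semisimple part $\tau$. These elements are equally likely, so $\sigma(\chi) \gg 1$.
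\end{proof}

\section{Proofs of Main Results}

{\bf Proof of Theorem \ref{main}.} The level is $O(r)$ in rank $r$, so the upper bound is trivial in bounded rank. In large rank, $G$ is a quotient of a simply connected classical group, and Theorem \ref{classical} applies.

To see that $\delta$ is optimal, let $2 \leq j < n/2$, $q \geq 4$ and $G = SL_{n}(q)$. Let $\theta$ be a faithful character of $\FF_{q}^{\times}$. Induce to $G$ the character $g \mapsto \theta(\det g|_{X})$ of the stabilizer of a $j$-dimensional subspace $X$. The result $\chi$ is irreducible, since $j \neq n-j$. Its degree is a Gaussian binomial coefficient, so $\ell(\chi) \asymp j$. For regular $\tau \in T_{w}$,
$$\chi(\tau) = \sum_{A}\theta\Bigl(\prod_{i \in A}\eps_{i}(\tau)\Bigr),$$
where $A$ runs over the $w$-invariant sets of size $j$.

Attach to each cycle $c$ the root of unity $\theta(\prod_{i \in c}\eps_{i}(\tau))$. These $(q-1)^{\rm th}$ roots of unity are uniformly distributed, subject only to having product $1$. Eliminate one of them. If $A(j)$ holds, the sum above is a non-zero Laurent polynomial in the others, and this polynomial does not depend on $q$. So it vanishes with probability tending to $0$ as $q \to \infty$. Therefore $\sigma(\chi) \to \PP(A(j))$ as $q \to \infty$. By \cite{EFG}, $\PP(A(j)) \asymp j^{-\delta}(\log j)^{-3/2}$.
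\hfill $\Box$

\medskip
{\bf Proof of Theorem \ref{both}.} There are finitely many sporadic groups, and $\sigma(\chi) > 0$ always. For the other groups, combine Theorem \ref{main} for $k = 1$ with Theorems \ref{alt} and \ref{converse}.
\hfill $\Box$

\medskip
{\bf Proof of Corollary \ref{law}.} Conditions (i) and (ii) are equivalent by Theorem \ref{both}, and (ii) clearly implies (iii). Since $M_{2}(\chi_{i}) = 1$, the $\chi_{i}$ are uniformly integrable, so (iii) implies (iv).

Finally, $\sigma(\chi) \leq M_{1}(\chi)$ by Burnside's argument. On the set of generators of a cyclic subgroup, either $\chi$ vanishes identically or the product of its values is a non-zero rational integer. In the second case the mean of $|\chi|$ on this set is at least $1$. So (iv) implies (ii).
\hfill $\Box$

\medskip
{\bf Proof of Corollary \ref{moment}.} Since $1/\delta < 12$, Theorem \ref{both}(i) gives $\ell(\chi) \ll \sigma(\chi)^{-12}$. By H\"older's inequality, $M_{1}(\chi)^{2} \leq \sigma(\chi)$ and
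$$1 = M_{2}(\chi) \leq M_{a}(\chi)^{2/a}\sigma(\chi)^{1-2/a}.$$
Both bounds follow.
\hfill $\Box$

\end{document}
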